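\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\newtheorem{Ex}[subsection]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\BigT}{\mathrm{Big}}
\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\bg}{\mathrm{big}}
\newcommand{\rmod}{\textup{mod-}}
\newcommand{\bfk}{\mathbf{k}}
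\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\GR}{G_{\RR}}
\newcommand{\TGR}{\Tilt(\cM_{\GR})}
\newcommand{\hTGR}{\widehat{\Tilt}(\cM_{\GR})}
\newcommand{\D}{\Delta}
\newcommand{\Na}{\nabla}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\isom}{\xrightarrow{\sim}}
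\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\IW}{{}^{I}W}

\title[Soergel's structure theorem for all real groups]{Soergel's structure theorem for all real groups with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ionov and Yun proved real analogs of Soergel's Structure Theorem and Endomorphism Theorem for quasi-split groups, with unipotent monodromy and coefficients of characteristic zero. We prove both theorems for every real form of a connected reductive group, with arbitrary monodromy and with coefficients in $\ZZ$ or in any field. The endomorphism algebra of the big tilting sheaf is built from the antispherical category of Soergel bimodules and the Demazure operators of the restricted root system. As an application we obtain a Koszul duality for $\GL_n(\RR)$ in characteristic $2$, in which the Vogan dual is replaced by $\GL_n(\RR)$ itself.
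\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Soergel's theorems for complex groups}
Two theorems of \cite{S} describe the principal block of category $\mathcal O$. The Endomorphismensatz computes the endomorphism ring of the big projective module. The Struktursatz says that the functor corepresented by this module is fully faithful on projective modules. They are the starting point for Koszul duality \cite{BGS}.

In geometry these theorems concern tilting sheaves on the flag variety \cite{BBM}, or free-monodromic tilting sheaves on the enhanced flag variety $G/U$ \cite{BY,BR}. The latter live over the completion of the group ring $R=\bfk[\pi_1(T)]$ at the augmentation ideal. Taylor \cite{T} removed the completion, and Eberhardt and Eteve \cite{EE} did so with $\bfk=\ZZ$. Their \emph{universal monodromic} Hecke category is the homotopy category of the category $\SBim$ of Soergel bimodules over $R$.

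\subsection{Soergel's theorems for real groups}
Let $\GR$ be a real form of a connected complex reductive group $G$. Soergel \cite{S2} conjectured that Vogan's character duality \cite{V} comes from a Koszul duality. Bezrukavnikov and Vilonen \cite{BV} proved this for quasi-split groups, using a Soergel functor on Harish-Chandra modules. Ionov and Yun \cite{IY} introduced tilting sheaves for the $\GR$-orbits on $G/U$ and proved the following.

\begin{Thm}[{\cite[Theorem 1.7]{IY}}]\label{T:IY}
Let $\bfk$ be algebraically closed of characteristic zero. Assume that $\GR$ is quasi-split and nice (a condition on rank one Levi subgroups, satisfied if $G$ is adjoint). Then there is a big free-monodromic tilting sheaf whose endomorphism ring is an explicit commutative algebra, and the functor it corepresents is fully faithful on free-monodromic tilting sheaves.
\end{Thm}

They deduce a Struktursatz for the remaining quasi-split groups by passing to an isogenous group. They leave open the case of groups that are not quasi-split, and they expect their results to persist in characteristic $p$ when $p$ is not too small. In this paper we remove all hypotheses on the real form and on the characteristic, as well as the restriction to unipotent monodromy.

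\subsection{Main results: Tilting sheaves with integral coefficients}
From now on $\bfk$ is $\ZZ$ or an arbitrary field. Let $\cM_{\GR}$ be the $\GR$-equivariant derived category of monodromic sheaves of $\bfk$-modules on $G/U$ whose stalks are finitely generated over $R$. Tilting sheaves are defined using the perversity of \cite{IY}, see Definition \ref{D:tilt}. The simplest one is the universal local system $\cT_0$ on the closed orbit.

\begin{Thm}[Theorem \ref{T:tilt}]\label{T:introtilt}
The tilting sheaves in $\cM_{\GR}$ are exactly the direct summands of the convolutions $\cT_0\star C$ with $C\in\SBim$. Moreover $K^b(\TGR)\simeq\cM_{\GR}$.
\end{Thm}

The corresponding statement of \cite{IY} rests on the Matsuki correspondence and Artin vanishing. We use a depth argument instead.

\subsection{Main results: Soergel's Structure Theorem for all real groups}
Let $A\subset T$ be a maximal split torus and $W_0$ the Weyl group of the restricted root system. Let $S=\bfk[X_*(A)]$, with basis $x^v$. It is an $R$-algebra through the norm map $X_*(T)\to X_*(A)$. For a simple restricted root $a$ of multiplicity $m_a$ put
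\begin{equation}\label{E:dem}
y_a=(-1)^{m_a}x^{\check a},\qquad s_a(x^v)=x^v\,y_a^{-\pair{a,v}},\qquad \partial_a=\frac{1}{1-y_a}(1-s_a).
\end{equation}
Let $\cD$ be the algebra of operators on $S$ generated by $S$ and the $\partial_a$. Up to the signs, this is the algebra of Demazure operators studied in \cite{KK}.

Let $I$ be the set of simple reflections of the centralizer of $A$. Let $\cN$ be the \emph{antispherical category} \cite{RW,LW} over $S$. It is obtained from $S\ot_R\SBim$ by killing the Bott--Samelson bimodules whose first letter lies in $I$. In Section \ref{SS:E} we write down a Soergel bimodule $C_{\bg}$. We put
\[
\cE=\End_{\cN}(C_{\bg}),\qquad \cT_{\bg}=\cT_0\star C_{\bg}.
\]
The definitions of $\cD$ and $\cE$ involve only the root datum and the action of complex conjugation on it.

\begin{Thm}[Theorems \ref{T:end} and \ref{T:str}]\label{T:main}
Let $\GR$ be any real form of a connected reductive group, and let $\bfk$ be $\ZZ$ or any field.
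\begin{enumerate}
\item (Endomorphismensatz) The action of $W_0$ on $S$ extends naturally to $\cE$. The ring $\End(\cT_{\bg})$ is isomorphic to the subring
\[
\cB=\cE\ot_S\cD\ \subset\ (\cE\ot_S\operatorname{Frac}S)\rtimes W_0 .
\]
\item The functor $\VV_\RR=\Hom(\cT_{\bg},-)\colon\TGR\to\rmod\cB$ commutes with the action of Soergel bimodules, and it sends $\cT_0\star C$ to $\Hom_{\cN}(C_{\bg},C)\ot_{\cE}\cB$.
\item (Struktursatz) The functor $\VV_\RR$ is fully faithful.
\end{enumerate}
\end{Thm}

Together with Theorem \ref{T:introtilt}, this describes $\cM_{\GR}$ in purely algebraic terms. After completion it describes the category of \cite{IY} for every real form (Corollary \ref{C:model}). If $\GR$ is quasi-split and $G$ has connected center, then $\cB$ is Morita equivalent to $\cD\ot_{R^W}R$. If moreover $G$ is adjoint, it is Morita equivalent to $S^{W_0}\ot_{R^W}R$, an integral form of the algebra in Theorem \ref{T:IY} (Corollary \ref{C:qs}).

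The proof has three steps. First, we find a quasi-split Levi subgroup $G'\subset G$ with the same split torus and the same group $W_0$, such that exactly one $(W_I,W(G'))$-double coset in $W$ is free. Convolution with the big tilting sheaf of $G'$ therefore sends all of $\cM_{\GR}$ into the subcategory generated by a single tilting sheaf $\Xi$. This is modeled on Irving's construction of self-dual projectives in parabolic category $\mathcal O$ \cite{Ir}, and it takes the place of microlocalization. Second, we construct an action of $\cD$ on $\Xi$ from rank one intertwining operators. The braid relations are forced by integrality. Third, we map $\cT_0$ to a Hecke translate of $\Xi$ with torsion-free cone. The Struktursatz then follows by the usual argument for double centralizer properties, as in \cite{KSX}.

\subsection{Application to Koszul duality in characteristic two}
We do not address Soergel's conjecture in characteristic zero here. In characteristic $2$, Koszul duality with the Vogan dual fails already for $\GL_1(\RR)$ (Example \ref{Ex:gl1}). For $\GL_n(\RR)$, Theorem \ref{T:main} shows what replaces it. Let $\check X$ be the flag variety of the dual group $\GL_n$. Let $\cC$ be the additive Karoubian subcategory of $D^b_{\GL_n(\RR)}(\check X,\bfk)$ generated by the constant sheaf on $\check X(\RR)$ under shifts and push-pull along the $\PP^1$-fibrations of $\check X$.

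\begin{Thm}[Theorem \ref{T:KD}]
Let $\GR=\GL_n(\RR)$ and let $\bfk$ be a field of characteristic $2$. There is a shift-invariant functor $\kappa\colon\cC\to\TGR$ which induces isomorphisms
\[
\Hom^\bullet(\cF,\cF')\ot_{H^*_{\GL_n}(\check X)}R\isom\Hom(\kappa\cF,\kappa\cF').
\]
After completion it gives a bijection between the indecomposable objects of $\cC$ up to shift and the indecomposable tilting sheaves.
\end{Thm}

Behind this is the classical fact that the mod $2$ cohomology of a real flag variety is that of the complex one with degrees halved. See \cite{Ho} for a sheaf-theoretic form of that fact.

\subsection{Organization of the paper}
Section \ref{S:Hk} recalls the universal monodromic Hecke category and extends its bimodule description to groups with disconnected center. Section \ref{S:real} constructs the group $G'$. Section \ref{S:tilt} proves Theorem \ref{T:introtilt}. Sections \ref{S:anti} and \ref{S:dem} realize $\cN$ and $\cD$ geometrically. We prove Theorem \ref{T:main} in Section \ref{S:str} and the Koszul duality in Section \ref{S:KD}.

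\section{Universal monodromic Hecke category}\label{S:Hk}

This section concerns only the complex group. All derived categories carry their standard dg enhancements. We write $\Hom^\bullet=\bigoplus_i\Hom^i$, and $\add$ for the closure under finite direct sums and direct summands.

\subsection{The setup}\label{SS:setup}
Let $B=TU\subset G$ be a Borel subgroup, $X=G/B$, $\Phi\supset\Phi^+$ the roots and $W$ the Weyl group. A simple reflection $s$ comes with a simple root $\alpha_s$, a parabolic subgroup $P_s$, a homomorphism $\varphi_s\colon\SL_2\to G$ and a projection $\pi_s\colon X\to G/P_s$. Let $R=\bfk[X_*(T)]$, with basis $e^v$. For $w\in W$ put
\[
c_w=\prod_{\beta>0,\ w^{-1}\beta<0}(1-e^{\check\beta})\in R .
\]

A complex on $G/U$ is \emph{monodromic} if its cohomology sheaves are locally constant along the right $T$-orbits. The ring $R$ acts on such a complex by monodromy. The Hecke category $\cH$ consists of the bounded $U$-equivariant monodromic complexes whose stalks are finitely generated over $R$. It is monoidal under convolution and acts on monodromic complexes from the right. We write $\cF\cK$ for $\cF\star\cK$ and keep the symbol $\star$ for morphisms. Unless we say otherwise, $R$ acts on morphisms in $\cH$ from the left.

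Let $\D_w$ and $\Na_w$ be the $!$- and $*$-extensions of the universal local system on $BwB/U$, placed in perverse degree zero. Let $\can_w\colon\D_w\to\Na_w$ be the canonical map. The unit object is $\delta=\D_e$. Convolution with $\D_w$ is the Radon transform:
\begin{equation}\label{E:radon}
(\cF\D_w)_{g}=R\Gamma_c(gU\dot w^{-1}U/U,\cF)[\ell(w)].
\end{equation}
We recall some standard calculations from \cite[Sections 2--4]{T} and \cite{EE}; they are insensitive to the center of $G$. The group $\Hom^\bullet(\D_v,\Na_w)$ is $R$ if $v=w$ and zero otherwise. We have $\D_v\D_w\cong\D_{vw}$ and $\Na_v\Na_w\cong\Na_{vw}$ when the lengths add, and $\Na_{w^{-1}}$ is inverse to $\D_w$. In particular every $\cK\in\cH$ has a dual, with $\Hom(\cF\cK,\cG)=\Hom(\cF,\cG\cK^\vee)$. For each $s$ there is an object $\cT_s$ with $\D_s\cT_s\cong\cT_s$ and with triangles
\begin{equation}\label{E:Ts}
\D_s\to\cT_s\xrightarrow{\epsilon}\delta\to,\qquad \delta\xrightarrow{\eta}\cT_s\to\Na_s\to,\qquad \epsilon\eta=1-e^{\check\alpha_s}.
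\end{equation}
We fix a reduced word $\underline w$ for each $w$, and write $\cT_{\underline w}$ for the corresponding product of objects $\cT_s$. By \eqref{E:Ts}, $\D_w$ is a complex of such products in degrees $\ge0$ with first term $\cT_{\underline w}$.

Suppose that $\cG$ is a shifted monodromic sheaf which is locally constant along the sets $g\varphi_s(\SL_2)U/U$. Since $\SL_2$ is simply connected, \eqref{E:radon} gives $\cG\D_s\cong\cG[-1]$. A bounded complex isomorphic to its own shift is zero. Therefore
\begin{equation}\label{E:kill}
\cG\cK=0\quad\text{whenever }\D_s\cK\cong\cK .
\end{equation}

We will use the following standard lemma several times.

\begin{Lem}\label{L:heart}
Let $\mathsf A$ be a full subcategory of an idempotent complete enhanced triangulated category. Assume that $\mathsf A=\add\mathsf A$ and $\Hom^i(\mathsf A,\mathsf A)=0$ for $i\neq0$. Then the thick subcategory generated by $\mathsf A$ is $K^b(\mathsf A)$. An object $\cF$ of it lies in $\mathsf A$ if $\Hom^i(\cF,\mathsf A)=\Hom^i(\mathsf A,\cF)=0$ for $i>0$.
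\end{Lem}
\begin{proof}
The first claim is proved as in \cite[1.5]{BBM}. In the second, the hypothesis lets us split off, one at a time, the extreme terms of a complex representing $\cF$.
\end{proof}

\subsection{Soergel bimodules}
If the center of $G$ is connected, put $G^+=G$. Otherwise put $G^+=G^{\mathrm{ad}}\times G/G^{\mathrm{der}}$. Let $q\colon G\to G^+$ be the isogeny, and let $T^+,R^+,\cH^+$ be the objects attached to $G^+$. The ring $R^+$ is graded by the finite group $X_*(T^+)/X_*(T)$. Its degree zero part is $R$, and $W$ preserves the grading.

\begin{Thm}[\cite{T} for fields, \cite{EE} for $\ZZ$]\label{T:TEE}
There is an $R^+$-bilinear monoidal equivalence between $\cH^+$ and the bounded homotopy category of the additive Karoubian monoidal category generated by the bimodules $R^+\ot_{(R^+)^s}R^+$. It sends $\cT_s$ to $R^+\ot_{(R^+)^s}R^+$, and the bimodules correspond to the tilting sheaves.
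\end{Thm}

The equivalence is given by a vanishing cycles functor, so it commutes with extension of scalars from $\ZZ$ to a field. Let $\SBim$ be the additive Karoubian monoidal category generated by the same bimodules inside the category of \emph{graded} $R^+$-bimodules and maps of degree zero.

\begin{Prop}\label{P:graded}
There is an $R$-bilinear monoidal equivalence $\cH\simeq K^b(\SBim)$ sending $\cT_s$ to $R^+\ot_{(R^+)^s}R^+$. For $C\in\SBim$, the $R$-modules $\Hom^\bullet(\D_w,C)$ are projective and lie in degree zero.
\end{Prop}
\begin{proof}
The functor $q_!\colon\cH\to\cH^+$ is monoidal and preserves $\D_w$, $\Na_w$ and $\cT_s$. It induces isomorphisms
\begin{equation}\label{E:q}
R^+\ot_R\Hom^\bullet(\cK,\cK')\isom\Hom^\bullet(q_!\cK,q_!\cK'),
\end{equation}
as one sees for $\cK=\D_v$ and $\cK'=\Na_w$. So the products of the $\cT_s$ have projective costalks in the right degrees, and no morphisms of nonzero cohomological degree between them. They generate $\cH$. Identify $q_!\cT_s$ with $R^+\ot_{(R^+)^s}R^+$ so that $\epsilon$ becomes multiplication. Then $\eta$ also has degree zero, since $\epsilon\eta$ is a nonzero element of $R$. Hence products of the objects $\D_s$ and $\Na_s$ give complexes of graded bimodules. By \eqref{E:q} and Lemma \ref{L:heart}, it suffices to show that $q_!f$ has degree zero for every morphism $f$ between products of the $\cT_s$.

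First let $f$ be an isomorphism between two products of the objects $\D_s,\Na_s$. Then $q_!f$ generates a graded $R^+$-module which is free of rank one. This module has a generator of degree zero, because $\operatorname{Pic}R=0$. All units of $R^+$ are homogeneous, so $q_!f$ is homogeneous. Now divide by the morphisms that factor through sums of nonempty products of the $\cT_s$. Both complexes become shifts of $\delta$. The endomorphism ring of $\delta$ becomes a graded quotient of $R^+$. It is nonzero, because $\cT_s$ kills the constant sheaf by \eqref{E:kill}. In this ring $q_!f$ becomes a unit lying in the image of $R$. So $q_!f$ has degree zero.

Next invert the central element $r=\prod_{\beta\in\Phi}(1-e^{\check\beta})$. Then \eqref{E:Ts} gives isomorphisms $\cT_s\cong\delta\oplus\D_s$ and $\D_s\cong\Na_s$ of degree zero. Combine them with the isomorphisms of the previous paragraph. We see that every product of the $\cT_s$ is isomorphic, in degree zero, to a sum of objects $\D_w$. These objects are now mutually orthogonal, with endomorphism ring $R[r^{-1}]$. This proves the claim after inverting $r$. That suffices, since the morphism spaces between products of the $\cT_s$ are torsion-free.
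\end{proof}

From now on we regard $\SBim$ as a subcategory of $\cH$. Its objects have duals in $\SBim$. The left and right actions of $R^W$ on $\cH$ agree. By Lemma \ref{L:heart}, $\SBim=\add\cT_\oplus$, where $\cT_\oplus=\bigoplus_{w\in W}\cT_{\underline w}$.

\subsection{The big tilting sheaf of a Levi subgroup}\label{SS:TJ}
Let $J$ be a set of simple reflections, $w_J$ the longest element of $W_J$, and $R^J=(R^+)^{W_J}$. By the Pittie--Steinberg theorem \cite{St}, $R^+$ is free of finite rank over $R^J$. It is a Frobenius extension, whose trace is the Demazure operator of $w_J$; see \cite[Section 4]{Eb}. Put
\[
\cT_J=R^+\ot_{R^J}R^+ .
\]
This is the equivariant $K$-theory of a flag variety. It is a direct summand of the equivariant $K$-theory $\cT_{\underline{w_J}}$ of a Bott--Samelson resolution. Taking the degree zero part of a retraction, we see that $\cT_J\in\SBim$.

The object $\cT_J$ is self-dual. It is a coalgebra, with comultiplication $f\ot g\mapsto f\ot1\ot g$ and with counit $\epsilon$ given by multiplication. Thus $\cF\cT_J$ is a cofree right comodule for every $\cF$, and composition with $\id\star\epsilon$ gives
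\begin{equation}\label{E:cofree}
\Hom_{\mathrm{comod}}(\cF\cT_J,\cG\cT_J)\isom\Hom(\cF\cT_J,\cG).
\end{equation}
For $C\in\SBim$ the group $W_J$ acts on $\cT_JC=R^+\ot_{R^J}C$ through the first factor. It acts on $\End(\cT_JC)$ by conjugation.

\begin{Lem}\label{L:TJ}
Let $\cK$ be a product of objects $\D_s,\Na_s$ with $s\in J$, and let $v\in W_J$ be the product of the corresponding reflections.
\begin{enumerate}
\item There is an isomorphism of comodules $\iota_\cK\colon\cT_J\isom\cK\cT_J$. Up to $R^\times$, it is canonical and compatible with products. For $\phi\in\End(\cT_JC)$ it carries $v(\phi)$ to $\id_\cK\star\phi$.
\item Under these isomorphisms $\can_v\star\id_{\cT_J}$ is multiplication by $c_v$, up to $R^\times$.
\item The $R$-module $\Hom^\bullet(\cT_J,\cK)$ is freely generated by $\epsilon_\cK=(\id\star\epsilon)\iota_\cK$. The object $\cT_J$ has a standard flag in which each $\D_v$, $v\in W_J$, occurs once. On $BvB/U$ the map $\epsilon_{\Na_v}$ is an isomorphism, and $\epsilon_{\D_v}$ is $c_v$ times an isomorphism.
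\item There are maps $\delta\to\cT_J\to\delta$ with composition $c_{w_J}$, such that the cone of the first is a successive extension of objects $\Na_v$, $v\in W_J$.
\end{enumerate}
\end{Lem}
\begin{proof}
The complex $\cK$ consists of free left $R^+$-modules on which the two actions of $R^J$ agree. Its cohomology is $R^+$ in degree zero, with right action twisted by $v$. So it is homotopy equivalent to $R^+$ as a complex of graded $(R^+,R^J)$-bimodules. Right multiplication by $f\in R^+$ corresponds to multiplication by $v(f)$. Tensoring over $R^J$ gives (1), since the ungraded endomorphism ring of $\cT_JC$ is $R^+\ot_{R^J}\End_{R^J\ot R^+}(C)$.

For (2) we may take $v=s$. The map on cohomology is $\ker\epsilon\to\operatorname{coker}\eta$, and its cokernel is $R^+/(\epsilon\eta)$.

For (3), note that $\Hom^\bullet(\cT_J,\cK)\cong\Hom^\bullet(\cK\cT_J,\cK)=\Hom^\bullet(\cT_J,\delta)=R\epsilon$. The case $\cK=\Na_v$ gives the stalks of $\cT_J$ and the claim about $\epsilon_{\Na_v}$. The claim about $\epsilon_{\D_v}$ then follows from (2).

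For (4), convolve $\D_{w_J}\to\cT_J\to\D_{w_J}$ with $\Na_{w_J}$ on the left, and use $\Na_{w_J}\D_v\cong\Na_{w_Jv}$.
\end{proof}

\section{Preliminaries on real groups}\label{S:real}

Here we fix notation for real groups and construct the quasi-split subgroup $G'$. For restricted root systems we refer to \cite{BT}.

\subsection{Real form}
Let $\sig$ be an anti-holomorphic involution of $G$ and $\GR=G^\sig$. We choose $A\subset T\subset B\subset P$ as follows: $A$ is a maximal split torus, $T$ is $\sig$-stable, and $P=LN$ is a minimal $\sig$-stable parabolic subgroup with $L=Z_G(A)$. The involution acts on $X_*(T)$ by $(\sig v)(z)=\sig(v(\bar z))$, with fixed lattice $X_*(A)$.

Let $I$ be the set of simple reflections of $L$, and $\Phi_I$ its root system. Let $\IW$ be the set of minimal representatives of $W_I\backslash W$. The involution $\sig$ is $-1$ on $\Phi_I$ and preserves $\Phi^+\smallsetminus\Phi_I$. Let $\Pi\subset X^*(A)$ be the set of simple restricted roots. We identify $W_0=N_G(A)/L$ with the group of elements of $W$ that commute with $\sig$ and preserve $\Phi_I^+$.

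\subsection{Real orbits on the flag variety}\label{SS:orbits}
We recall some facts from \cite[Sections 4 and 6]{IY}. Each $\GR$-orbit $O_\lam\subset X$ contains a point $gB$ such that $gTg^{-1}$ is $\sig$-stable. This gives a real structure $\sig_\lam$ on $T$ which depends only on $\lam$. Let $n_\lam$ be the rank of $X_*(T)^{\sig_\lam}$, and put $p_\lam=\lfloor(\dim O_\lam+n_\lam)/2\rfloor$. The unique closed orbit is $O_0=\GR P/B$.

Let $s$ be a simple reflection with $\sig_\lam\alpha_s>0$. Then $O_\lam$ is closed in $Y=\pi_s^{-1}\pi_s(O_\lam)$, and there are two cases.
\begin{itemize}
\item \emph{Complex step}: $\sig_\lam\alpha_s\ne\alpha_s$. The orbit $O_\lam$ meets each fiber of $\pi_s|_Y$ in a point. Its complement in $Y$ is the orbit $O_\mu$ of $g\dot sB$. We have $\sig_\mu=s\sig_\lam s$ and $p_\mu=p_\lam+1$.
\item \emph{Real step}: $\sig_\lam\alpha_s=\alpha_s$. The orbit $O_\lam$ meets each fiber in a circle. Its complement in $Y$ consists of one or two orbits $O_\mu$. We have $\sig_\mu=s\sig_\lam=\sig_\lam s$ and $p_\mu=p_\lam$.
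\end{itemize}
Every non-closed orbit $O_\mu$ arises from a smaller orbit by such a step.

\subsection{The rings $S_\lam$ and $\cD$}\label{SS:D}
The paths $v(e^{\pi i\tau})$, $0\le\tau\le1$, identify $X_*(T)^{\sig_\lam}$ with $\pi_1(T/T^{\sig_\lam})$. Let $S_\lam$ be the group ring of this lattice, with basis $x^v$. The projection $T\to T/T^{\sig_\lam}$ induces the finite homomorphism
\begin{equation}\label{E:norm}
R\to S_\lam,\qquad e^v\mapsto x^{v+\sig_\lam v}.
\end{equation}
Put $S=S_0$ and $Q=\operatorname{Frac}S$. The field $Q$ is obtained from $S$ by inverting the nonzero elements in the image of $R^W$. The image of $1-e^{\check\beta}$ in $S$ is nonzero if $\beta\notin\Phi_I$.

Let $\rho$ be the half sum of $\Phi^+$. We let $W_0$ act on $S$ by
\begin{equation}\label{E:action}
w(x^v)=(-1)^{\pair{\rho-w^{-1}\rho,\,v}}\,x^{wv}.
\end{equation}
The map $R\to S$ is $W_0$-equivariant. Since $\rho-s_a\rho$ restricts to $(m_a+2m_{2a})a$ on $A$, the reflection $s_a$ acts as in \eqref{E:dem}. In particular $s_a(y_a)=y_a^{-1}$. We regard $\cD$ as the subring of $Q\rtimes W_0$ generated by $S$ and the $\partial_a$, $a\in\Pi$.

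\begin{Prop}\label{P:levi}
There is $\zeta\in X_*(T)\ot\QQ$ with $\sig\zeta=-\zeta$ and $\pair{\beta,\zeta}>0$ for all $\beta\in\Phi_I^+$, whose centralizer $G'$ has the following properties. We write $\Phi'$ and $W'$ for its root system and Weyl group.
\begin{enumerate}
\item The Borel subgroup $B'=B\cap G'$ is $\sig$-stable. The set of simple restricted roots of $G'$ is $\Pi$, and $(W')^\sig=W_0$. The multiplicity of $a\in\Pi$ in $G'$ is congruent to $m_a$ modulo $2$.
\item If $y\in W$ and $y\Phi'\cap\Phi_I=\varnothing$, then $y\in W_IW'$.
\end{enumerate}
\end{Prop}
\begin{proof}
The involution $\alpha\mapsto\alpha^*=w_I\sig\alpha$ permutes the simple roots. Restriction to $A$ identifies its orbits outside $\Phi_I$ with $\Pi$. Start with the half sum $\check\rho_I$ of the positive coroots of $L$. For each orbit $\{\alpha,\alpha^*\}$ of size two outside $\Phi_I$, add a multiple of the difference $\check\omega_\alpha-\check\omega_{\alpha^*}$ of fundamental coweights, so that the result is orthogonal to $\alpha$. This defines $\zeta$. It satisfies $\sig\zeta=-\zeta$ and agrees with $\check\rho_I$ on $\Phi_I$.

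We claim that each $a\in\Pi$ is the restriction of a root in $\Phi'$. This is clear for orbits of size two. Suppose $a$ comes from $\alpha=\alpha^*$. The restricted root space $\mathfrak g_a$ is then the sum of the root spaces with roots in $\alpha+\ZZ\Phi_I$. It is an irreducible $L$-module \cite{ABS}. It is $\sig$-stable and $L^{\mathrm{der}}(\RR)$ is compact, so it is an orthogonal representation of $L^{\mathrm{der}}$. An irreducible self-dual representation is orthogonal exactly when its weights pair integrally with $\check\rho_I$ \cite[Chapter VIII, \S7]{Bo}. Restricting to a principal $\mathfrak{sl}_2$, we see that some weight of $\mathfrak g_a$ is orthogonal to $\check\rho_I$. This weight lies in $\Phi'$.

(1) Since $\Phi'\cap\Phi_I=\varnothing$, the group $B'$ is $\sig$-stable. The restricted roots of $G'$ are restricted roots of $G$ and include $\Pi$, so $\Pi$ is their base. Hence $(W')^\sig$ maps isomorphically to $N_G(A)/L$. It fixes $\zeta$, so it preserves $\Phi_I^+$ and equals $W_0$. The roots of $\mathfrak g_a$ outside $\Phi'$ are paired by $\sig$, which gives the congruence.

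(2) Let $h$ be the half sum of the positive coroots of $G'$. It is fixed by $\sig$, and $\pair{a,h}=1$ for $a\in\Pi$. So $h$ is integral on $\Phi$ and vanishes exactly on $\Phi_I$. Its stabilizer is $W_I$. Multiplying $y$ on the right by an element of $W'$, we may assume that $y^{-1}h$ is dominant for $G'$. The hypothesis then gives $\pair{\beta,y^{-1}h}\ge1=\pair{\beta,h}$ for every simple root $\beta$ of $G'$. Now $h$ is a positive combination of the corresponding coroots. Hence $(h,y^{-1}h)\ge(h,h)$ for a $W$-invariant inner product. The two vectors have the same length, so $y^{-1}h=h$.
\end{proof}

For example, $G'_\RR=\GL_n(\CC)$ if $\GR=\GL_n(\HH)$. If $\GR=\SO(p,q)$ with $p>q+2$, then $G'_\RR$ is the product of a compact torus with $\SO(q+1,q)$ or $\SO(q+2,q)$. If $\GR$ is quasi-split, then $G'=G$.

Let $d\in W$ be the shortest element such that $d^{-1}\zeta$ is dominant. For the rest of the paper $J$ is the set of simple reflections fixing $d^{-1}\zeta$. Thus $W'=dW_Jd^{-1}$ and $d\Phi_J^+=\Phi'\cap\Phi^+$.

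\begin{Lem}\label{L:d}
\begin{enumerate}
\item We have $dW_J\subset\IW$, and $d$ is the minimal element of $W_IdW_J$.
\item If $y$ is the minimal element of any other double coset, then $ys=ty$ for some $s\in J$ and $t\in I$.
\item The letters of $\underline d$ define a sequence of complex steps from $O_0$ to the orbit of $\dot dB$.
\end{enumerate}
\end{Lem}
\begin{proof}
Part (1) holds because $\zeta$ is positive on $\Phi_I^+$. In (2), Proposition \ref{P:levi}(2) shows that $y\Phi_J\cap\Phi_I$ is nonempty. By Kilmoyer's theorem \cite[Section 2.7]{Ca}, it is spanned by the roots of the form $y\alpha_s=\alpha_t$ that it contains.

For (3), let $us$ be an initial segment of $\underline d$ and $\beta=u\alpha_s$. Then $\beta>0$ and $\pair{\beta,\zeta}<0$. So $\beta\notin\Phi_I$, and $\sig\beta$ is a positive root with $\pair{\sig\beta,\zeta}>0$. Therefore $\sig\beta\ne\beta$ and $d^{-1}\sig\beta>0$. Hence $u^{-1}\sig\beta>0$, which says that the step is complex.
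\end{proof}

\section{Hecke action and tilting sheaves}\label{S:tilt}

In this section we compute a few convolutions and use them to classify tilting sheaves.

\subsection{The category $\cM_{\GR}$}
Let $\cM=\cM_{\GR}$ be the category of bounded $\GR$-equivariant monodromic complexes on $G/U$ whose stalks are finitely generated over $R$. Let $i_\lam\colon\widetilde O_\lam\to G/U$ be the preimage of $O_\lam$. The orbits are semialgebraic, so finite generation is preserved by $i_{\lam*}$, by $i_\lam^!$ and by the action of $\cH$.

The map $\GR\backslash\widetilde O_\lam\to T/T^{\sig_\lam}$, $gtU\mapsto t$, is a gerbe for a contractible group. So the category attached to $\widetilde O_\lam$ is the bounded derived category of finitely generated $S_\lam$-modules. Let $\cL_\lam$ correspond to $S_\lam$, and put
\[
\D_\lam=i_{\lam!}\cL_\lam[p_\lam],\qquad \Na_\lam=i_{\lam*}\cL_\lam[p_\lam],\qquad \cT_0=\D_0=\Na_0 .
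\]
Then $\End(\D_\lam)=\End(\Na_\lam)=S_\lam$. By \eqref{E:kill}, $\cT_0\cT_t=0$ for $t\in I$.

\begin{Def}\label{D:tilt}
An object $\cT\in\cM$ is a \emph{tilting sheaf} if, for every $\lam$, both $i_\lam^*\cT$ and $i_\lam^!\cT$ are projective $S_\lam$-modules placed in degree $-p_\lam$. These objects form the category $\TGR$.
\end{Def}

Filtering by orbits shows that $\Hom^i(\cT,\cT')=0$ for $i\ne0$ if $\cT$ and $\cT'$ are tilting.

\begin{Lem}\label{L:closed}
If $y\notin W_0W_I$, then $i_0^*(\cT_0\D_y)=0$. If $w\in W_0$, there is a map $t_w\colon\cT_0\D_w\to\cT_0$ which is an isomorphism on $\widetilde O_0$. It is unique up to $S^\times$, and
\[
f\circ t_w=t_w\circ(w(f)\star\id)\qquad\text{for }f\in S .
\]
\end{Lem}
\begin{proof}
We apply \eqref{E:radon} at $g=1$. The real Bruhat decomposition gives $\GR P=\bigsqcup_{w\in W_0}N(\RR)\dot wP$. This set lies in $BW_0W_IB$, which proves the first claim.

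Let $w\in W_0$, with $\dot w\in\GR$. The set $U\dot w^{-1}U/U$ maps isomorphically to a Schubert cell of $G/P$. It meets $\widetilde O_0$ in the real points of this cell. These form a real vector space of dimension $\ell(w)$, on which $A(\RR)$ acts with determinant $\rho-w^{-1}\rho$. So the stalk is $S[p_0]$.

The monodromy of $x^v$ is transport along the path $v(e^{\pi i\tau})$, followed by the action of $v(-1)\in\GR$. The path moves each point of the real cell along $(wv)(e^{\pi i\tau})$ inside its $T$-orbit. The element $v(-1)$ changes the orientation of the cell by the sign in \eqref{E:action}. Hence the monodromy is multiplication by $w(x^v)$.
\end{proof}

The next lemma is a universal form of rank one calculations in \cite{LV} and \cite[Section 6]{IY}.

\begin{Lem}\label{L:rank1}
Let $\sig_\lam\alpha_s>0$, and use the notation of Section \ref{SS:orbits}.
\begin{enumerate}
\item For a complex step, $\D_\lam\D_s\cong\D_\mu$ and $\Na_\lam\Na_s\cong\Na_\mu$. The element $x^v\in S_\mu$ acts as $x^{sv}\star\id$.
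\item For a real step there are integers $k_\mu\ge1$ and triangles
\[
\textstyle\bigoplus_\mu\D_\mu^{\oplus k_\mu}\to\D_\lam\D_s\xrightarrow{\ t\ }\D_\lam\to,\qquad
\Na_\lam\to\Na_\lam\Na_s\to\bigoplus_\mu\Na_\mu^{\oplus k_\mu}\to .
\]
\item For a real step put $\xi=x^{\check\alpha_s}\in S_\lam$. There is a map $\var\colon\D_\lam\to\D_\lam\D_s$ with $\var\circ t=(1-\xi)\star\id$. The map $\var\star\id_\cK$ is an isomorphism whenever $\D_s\cK\cong\cK$.
\end{enumerate}
\end{Lem}
\begin{proof}
The stalks of $\D_\lam\D_s$ vanish away from $Y$. For a complex step, the line in \eqref{E:radon} meets $\widetilde O_\lam$ in one point if its base point lies over $O_\mu$, and misses it otherwise. This gives the claims about $\D_\lam\D_s$ in (1).

For a real step we may assume that $g\varphi_sg^{-1}$ is defined over $\RR$. Pull back along the map $\CC^2\smallsetminus0\to G/U$ induced by $g\varphi_s$. The preimage of $\widetilde O_\lam$ is $\CC^\times\cdot(\RR^2\smallsetminus0)$. On it, $\cL_\lam$ comes from the local system on the circle $\CC^\times/\RR^\times$ with stalk $S_\lam$ and monodromy $\xi$. The Radon transform at a vector $u$ integrates over the line $\det(u,\cdot)=1$.

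If $u$ lies over $O_\lam$, this line meets $\widetilde O_\lam$ in a copy of $\RR$. As in Lemma \ref{L:closed} we get $i_\lam^*(\D_\lam\D_s)\cong\cL_\lam[p_\lam]$. Otherwise the intersection is a circle. It maps homeomorphically to $\CC^\times/\RR^\times$, because $\det(u,\cdot)\colon\RR^2\to\CC$ is an isomorphism. So the stalk is $S_\lam/(1-\xi)$ in degree $-p_\mu$. The lattice $X_*(T)^{\sig_\mu}$ consists of the $v\in X_*(T)^{\sig_\lam}$ orthogonal to $\alpha_s$. These cocharacters centralize $\varphi_s(\SL_2)$, so $S_\mu$ acts on the stalk through the inclusion $S_\mu\subset S_\lam$. This lattice embeds with finite index in $X_*(T)^{\sig_\lam}/\ZZ\check\alpha_s$. Hence the stalk is a nonzero free $S_\mu$-module, and we have the first triangle.

In both cases, the costalks of $\Na_\lam\Na_s$ are given by $\Hom^\bullet(\D_\nu,\Na_\lam\Na_s)=\Hom^\bullet(\D_\nu\D_s,\Na_\lam)$. They vanish away from $Y$, so $\Na_\lam\Na_s$ is a $*$-extension from $Y$. The costalk at $\lam$ is zero for a complex step and free of rank one for a real step. Over the open part $Y\smallsetminus O_\lam$, the canonical map $\D_\lam\D_s\to\Na_\lam\Na_s$ is an isomorphism. This completes (1) and (2).

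For (3), note that the first triangle is a short exact sequence of sheaves, up to shift. The endomorphism $(1-\xi)\star\id$ kills the subsheaf. So it factors as $\var\circ t$, and $\var$ is injective. The cokernel $\cG$ of $\var$ is the top cohomology sheaf of $(\D_\lam/(1-\xi))\D_s$. On $\CC^2\smallsetminus0$, the sheaf $\D_\lam/(1-\xi)$ comes from a constant sheaf $V$ on $\PP^1(\RR)$. So the stalk of $\cG$ at $u$ is $H^1_c(\PP^1(\RR)\smallsetminus[u],V)$. The natural map to the constant sheaf with stalk $H^1(\PP^1(\RR),V)$ is an isomorphism. Now apply \eqref{E:kill}.
\end{proof}

\begin{Def}
A covariant or contravariant cohomological functor $F$ on $\cH$ is \emph{antispherical} if each $F^\bullet(\cK)$ lives in finitely many degrees, and $F(\cT_t\cK)=0$ for all $t\in I$ and all $\cK$.
\end{Def}

\begin{Lem}\label{L:anti}
Let $F$ be antispherical.
\begin{enumerate}
\item Suppose $F$ takes values in $S$-modules, and $F^\bullet(\Na_y)$ is finitely generated projective and lies in degree zero for all $y\in\IW$. Then the same holds for $F^\bullet(\Na_yC)$, for all $y\in\IW$ and $C\in\SBim$. The analogous statement holds with $\D_y$ in place of $\Na_y$.
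\item If $y\notin W_IdW_J$, then $F^\bullet(\Na_y\cT_J)=0$.
\end{enumerate}
\end{Lem}
\begin{proof}
By \eqref{E:Ts} we have $F(\Na_t\cK)\cong F(\cK[1])$ for $t\in I$. Suppose that $ys=ty>y$ with $t\in I$, and that $\Na_s\cK\cong\cK$. Then $\Na_y\cK\cong\Na_t\Na_y\cK$, so $F^\bullet(\Na_y\cK)$ is isomorphic to its own shift. Hence it vanishes.

(1) It suffices to show that the antispherical functor $\cK\mapsto F(\cK\cT_s)$ again satisfies the hypothesis. If $ys\in\IW$, then $\Na_y\cT_s$ is an extension of $\Na_y$ and $\Na_{ys}$ in some order. Otherwise $ys=ty>y$ for some $t\in I$, and $F^\bullet(\Na_y\cT_s)=0$. The argument for $\D_y$ is the same.

(2) Up to shift, $F^\bullet(\Na_y\cT_J)$ depends only on the double coset of $y$. Take $y$ minimal and use Lemma \ref{L:d}(2).
\end{proof}

\begin{Thm}\label{T:tilt}
We have $\TGR=\add(\cT_0\cT_\oplus)$ and $K^b(\TGR)\simeq\cM$. For $y\in\IW$ and $\cT$ tilting, $\Hom^\bullet(\cT,\cT_0\Na_y)$ is a projective $S$-module in degree zero.
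\end{Thm}
\begin{proof}
Let $\cT\in\add(\cT_0\cT_\oplus)$. For an automorphism $\phi$ of $\Phi$, let $\ell(\phi)$ be the number of positive roots that it makes negative. This function is subadditive. Call a pair $(\lam,y)$, with $y\in W$, \emph{admissible} if $\ell(\sig_\lam y)=\ell(\sig_\lam)+\ell(y)$. We show by induction on $\dim O_\lam$ that for admissible pairs
\begin{equation}\label{E:two}
\Hom^\bullet(\cT,\Na_\lam\Na_y)\quad\text{and}\quad\Hom^\bullet(\D_\lam\D_y,\cT)
\end{equation}
are projective $S_\lam$-modules in degree zero. They are finitely generated in any case.

If $(0,y)$ is admissible, then $y\in\IW$. Consider the antispherical functors $\cK\mapsto\Hom(\cT_0,\cT_0\cK)$ and $\cK\mapsto\Hom(\cT_0\cK,\cT_0)$. By Lemma \ref{L:closed} and adjunction, their values on $\Na_y$ and on $\D_y$ respectively are $S$ for $y\in W_0$, and zero for the other $y\in\IW$. Lemma \ref{L:anti}(1) and adjunction give the claim for $\lam=0$ and all $y\in\IW$.

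Let $\mu$ arise from $\lam$ by a step $s$, and let $(\mu,y)$ be admissible. For a complex step $\ell(\sig_\mu)=\ell(\sig_\lam)+2$. Subadditivity shows that $sy>y$ and that $(\lam,sy)$ is admissible. We conclude by Lemma \ref{L:rank1}(1).

For a real step $\ell(\sig_\mu)=\ell(\sig_\lam)+1$. Since $\sig_\mu=s\sig_\lam=\sig_\lam s$, we find that $sy>y$ and that both $(\lam,y)$ and $(\lam,sy)$ are admissible. Take either kind of module in \eqref{E:two}, and let $M^\bullet$ be the sum of these modules for the pairs $(\mu,y)$, with multiplicities $k_\mu$. By Lemma \ref{L:rank1}(2) it lies in degrees $-1$ and $0$, and there is an exact sequence of $R^W$-modules
\[
0\to M^{-1}\to M_1\to M_2\to M^0\to0
\]
with $M_1,M_2$ projective over $S_\lam$. Put $n=\dim S_\lam$, so that $\dim S_\mu=n-1$. Both rings are regular and finite over $R^W$, and all their maximal ideals have full height. The module $M_1$ has no nonzero submodule of dimension less than $n$. So $M^{-1}=0$. Then $M^0$ has depth at least $n-1$ at every maximal ideal. By the Auslander--Buchsbaum formula it is projective over $S_\mu$. This finishes the induction.

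Taking $y=e$ shows that $\cT$ is tilting. The thick subcategory generated by $\cT_0\cT_\oplus$ is stable under $\cH$. By Lemma \ref{L:rank1} it contains every $\D_\lam$, so it is $\cM$. Lemma \ref{L:heart} gives the rest.
\end{proof}

\subsection{Completion}\label{SS:comp}
Let $\bfk$ be a field and $\widehat R$ the completion of $R$ at the augmentation ideal $\mathfrak m$. Let $\hTGR$ be the Karoubi envelope of $\TGR\ot_R\widehat R$, where $R$ acts by monodromy.

If $\bfk$ is algebraically closed of characteristic zero, this is the category of free-monodromic tilting sheaves of \cite{IY}. Indeed, send $\cF\in\cM$ to the pro-object $(\cF\ot^{\mathbb L}_RR/\mathfrak m^n)_n$. Then $\D_\lam$ and $\Na_\lam$ go to the sums of all the free-monodromic standard, respectively costandard, objects attached to $\lam$. Checking on these objects shows that the functor identifies $\Hom^\bullet\ot_R\widehat R$ with $\Hom^\bullet$ in the completed category. It preserves tilting sheaves, and their images generate. So Lemma \ref{L:heart} applies.

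\section{The antispherical category}\label{S:anti}

The Hecke category and the ring $S=\End(\cT_0)$ supply some of the morphisms between tilting sheaves. In this section we express these morphisms by a cohomological functor.

\subsection{Definition}
The category $\cN$ has the same objects as $\SBim$. The module $\Hom_\cN(C',C)$ is the quotient of $S\ot_R\Hom(C',C)$ by the span of the morphisms that factor through some $\cT_tC''$, with $t\in I$ and $C''\in\SBim$. The category $\SBim$ acts on $\cN$ from the right. Since $\cT_0\cT_t=0$, the assignment $C\mapsto\cT_0C$ is a functor $\cN\to\TGR$.

For $\cK\in\cH$ let $\Gamma_P\cK=i_*i^!\cK$, where $i\colon P/U\to G/U$ is the closed embedding. For $\cK,\cK'\in\cH$ put
\[
N^\bullet(\cK',\cK)=\Hom^\bullet\bigl(\cT_0,\ \cT_0\,\Gamma_P(\cK\cK'^\vee)\bigr).
\]
This is an $S$-module through the first copy of $\cT_0$. Adjunction gives natural maps
\begin{equation}\label{E:N}
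S\ot_R\Hom^\bullet(\cK',\cK)\to N^\bullet(\cK',\cK)\to\Hom^\bullet(\cT_0\cK',\cT_0\cK).
\end{equation}

\begin{Prop}\label{P:N}
\begin{enumerate}
\item The functor $N$ is antispherical in each variable.
\item The first map in \eqref{E:N} is bijective if $\cK=\Na_y$ and $\cK'$ is a successive extension of objects $\D_{y'}$, where $y$ and all $y'$ lie in $\IW$.
\item For $C,C'\in\SBim$ it induces an isomorphism $\Hom_\cN(C',C)\isom N^0(C',C)$.
\end{enumerate}
\end{Prop}
\begin{proof}
(1) Let $t\in I$. Left and right convolution with the self-dual object $\cT_t$ preserve the objects supported on $P/U$. So they commute with $\Gamma_P$. Now use $\cT_0\cT_t=0$, in the target or, after adjunction, in the source.

(2) Let $\cK'=\D_{y'}$. For $u\in W_I$ we have $\Hom^\bullet(\D_u,\cK\cK'^\vee)=\Hom^\bullet(\D_{uy'},\Na_y)$. So $\Gamma_P(\cK\cK'^\vee)$ is $\delta$ if $y=y'$, and zero otherwise. All modules involved are free and lie in degree zero, so the claim passes to extensions.

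(3) By adjunction we may take $C'=\delta$. Put $F(\cK)=\Hom(\cT_0,\cT_0\cK)$. Filter $\Gamma_PC$ by the dimension of the strata. By Proposition \ref{P:graded}, the $j$-th graded piece $\cK_j$ lies in $\add\{\Na_u\mid u\in W_I,\ \ell(u)=j\}$. So $F^\bullet(\cK_j)$ lies in degree $-j$. Therefore $N^0(\delta,C)$ is the cokernel of the connecting map
\[
F^{-1}(\cK_1)\to F^0(\cK_0)=S\ot_R\Hom(\delta,C).
\]
For $t\in I$ the map $\Hom(\cT_t,C)\to\Hom(\D_t,C)$ is surjective. So there is a map $\bigoplus_{t\in I}\cT_t^{\oplus n}\to\Gamma_PC$ which induces a split surjection onto $\cK_1$. By naturality, the image of the connecting map lies in the span of the morphisms that factor through the $\cT_t$. Conversely, any morphism that factors through some $\cT_tC''$ vanishes in $N^0(\delta,C)$ by (1).
\end{proof}

\section{Demazure operators}\label{S:dem}

In this section we define the tilting sheaf $\Xi$ and construct an action of $\cD$ on it.

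\subsection{Passing to the quasi-split subgroup}
Put
\[
\Theta=\cT_{\underline d}\cT_J\in\SBim,\qquad \Xi=\cT_0\Theta,\qquad \D'=\cT_0\D_d .
\]
The cones of the maps $\D_d\to\cT_{\underline d}\to\Na_d$ are generated by the $\Na_y$ with $y<d$. These $y$ lie outside $W_IdW_J$. Apply Lemma \ref{L:anti}(2) to the cohomology sheaves of $\cT_0\cK$. We obtain isomorphisms of comodules
\begin{equation}\label{E:Xi}
\D'\cT_J\isom\Xi\isom\cT_0\Na_d\cT_J .
\end{equation}

By Lemmas \ref{L:d}(3) and \ref{L:rank1}(1), $\D'$ is the standard object of the orbit of $\dot dB$. The parabolic subgroup $P'=\dot dP_J\dot d^{-1}$ is defined by $\zeta$, so it is opposite to $\sig(P')$. Hence $\GR P'$ is open in $G$, and $\GR\cap P'=G'_\RR$. The open set $\GR\dot dP_J/U$ is therefore $\GR\times^{G'_\RR}(G'/U')$, where $U'$ is the unipotent radical of $B'$.

Extension by zero from this set is a full embedding $\cM_{G'_\RR}\to\cM$. It commutes with convolution by objects supported on $P_J/U$. After a shift, it sends the object $\cT_0$ of $G'_\RR$ to $\D'$, compatibly with the actions of $S$. So we may apply Lemmas \ref{L:closed} and \ref{L:rank1} to $G'$, with $\D'$ in the role of $\cT_0$. By Proposition \ref{P:levi}(1), the groups $G$ and $G'$ give the same elements $y_a$ and the same action of $W_0$ on $S$.

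In the rest of this section we conjugate by $d$ to identify $W_J$ and $\Phi_J$ with $W'$ and $\Phi'$. Then $W_0\subset W_J$, and $R$ acts on $\D'$ through the map $R\to S$ of \eqref{E:norm}. The concatenation of reduced words for the letters of a reduced word in $W_0$ is reduced in $W_J$.

\subsection{The algebra $\cA$}
Let $\cA$ be the ring of comodule endomorphisms of $\Xi=\D'\cT_J$. It contains $S$. For $w\in W_0$ put
\[
\theta_w=(t_w\star\id_{\cT_J})\circ(\id_{\D'}\star\iota_{\D_w})\in\cA,
\]
with $\theta_e=1$. By Lemma \ref{L:closed}, $f\theta_w=\theta_w\,w(f)$ for $f\in S$. Since $R^W$ is central, $\cA_Q=\cA\ot_SQ$ is a ring. We write $\sim$ for equality up to $S^\times$.

\begin{Thm}\label{T:dem}
There is an isomorphism $\cD\cong\cA$ which is the identity on $S$ and sends each $s_a$ to an element of $Q^\times\theta_{s_a}$. The ring $\cD$ is free over $S$ on either side, with a basis containing $1$.
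\end{Thm}

The proof is given in Section \ref{SS:pfdem}, after two lemmas.

\begin{Lem}\label{L:filt}
\begin{enumerate}
\item The right $S$-module $\cA$ is free, and $\Hom^i(\Xi,\D')=0$ for $i\ne0$. We have $\cA_Q=\bigoplus_{w\in W_0}\theta_wQ$ and $\cA\cap Q=S$.
\item Let $Z\subset W_J$ be closed downwards in the Bruhat order, and put $\cA_Z=\cA\cap\bigoplus_{v\in Z\cap W_0}\theta_vQ$. If $w\in W_0$ is maximal in $Z$, then the image of $\cA_Z$ in $\theta_wQ$ is $\theta_wc_w^{-1}S$.
\item If $w,w'\in W_0$ and their lengths add, then $\theta_{ww'}c_{ww'}^{-1}\sim(\theta_{w'}c_{w'}^{-1})(\theta_wc_w^{-1})$.
\end{enumerate}
\end{Lem}
\begin{proof}
By \eqref{E:cofree}, $\cA=\Hom(\D'\cT_J,\D')$, and $\theta_w$ corresponds to $t_w\circ(\id\star\epsilon_{\D_w})$. By Lemma \ref{L:closed}, $\Hom^\bullet(\D'\D_v,\D')$ is $t_vS$ for $v\in W_0$, and zero for the other $v\in W_J$. So the standard flag of $\cT_J$ gives the freeness and the vanishing.

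Let $\cT_J|_Z$ be the $*$-restriction of $\cT_J$ to the closed union of strata indexed by $Z$. Then $\Hom(\D'(\cT_J|_Z),\D')$ is a submodule of $\cA$ of rank $|Z\cap W_0|$, with free quotient. It contains $\theta_v$ for $v\in Z\cap W_0$. If $w\in W_0$ is maximal in $Z$, it surjects onto $t_wS$, with kernel the submodule attached to $Z\smallsetminus\{w\}$. Under this surjection $\theta_w$ maps to $t_wc_w$ up to a unit, by Lemma \ref{L:TJ}(3). Since $c_w\ne0$ in $S$, the $\theta_v$ are linearly independent and this submodule is $\cA_Z$. This proves (1) and (2).

We have $c_{ww'}=c_w\,w(c_{w'})$. So for (3) it suffices to show that $t_{w'}\circ(t_w\star\id)$ is an isomorphism on the closed orbit of $G'_\RR$. That orbit is the set of real Borel subgroups of $G'$. Let $\cG$ be the cone of $t_w$. If $\cG\D_{w'}$ had a nonzero stalk at a real Borel subgroup $B_3$, there would be a real $B_1$ and a non-real $B_2$, with $(B_1,B_2)$ in relative position $w$ and $(B_2,B_3)$ in relative position $w'$. Since the lengths add, $B_2$ is determined by $B_1$ and $B_3$. As $\sig$ fixes $w$ and $w'$, it fixes $B_2$. This is a contradiction.
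\end{proof}

\begin{Lem}\label{L:tau}
For each $a\in\Pi$ there is a unit $\tau_a\in\cA$ with $\theta_{s_a}c_{s_a}^{-1}\sim(1-y_a)^{-1}\tau_a$.
\end{Lem}
\begin{proof}
Let $\alpha_s$ be a simple root of $G'$ restricting to $a$, and let $\alpha_{s'}=\sig\alpha_s$. There are three cases, corresponding to $\SL_2(\RR)$, $\SL_2(\CC)$ and $\mathrm{SU}(2,1)$.

1) Suppose $s=s'$. Then $s_a=s$. With $\xi=x^{\check\alpha_s}$ we have $y_a=-\xi$ and $c_{s_a}=1-\xi^2$. By Lemma \ref{L:rank1}(3) with $\cK=\cT_J$, the element $\theta_{s_a}$ is $1-\xi$ times a unit of $\cA$.

2) Suppose $s\neq s'$ commute. Then $s_a=ss'$, $y_a=x^{\check\alpha_s+\check\alpha_{s'}}$ and $c_{s_a}=(1-y_a)^2$. The complex steps $s$ and $s'$ lead from the closed orbit to the same orbit, because $ss'$ has a real representative. So $\D'\D_s\cong\D'\D_{s'}$. Consider the composition
\[
\D'\D_s\D_{s'}\cong\D'\D_{s'}\D_{s'}\xrightarrow{\id\star\can\star\id}\D'\Na_{s'}\D_{s'}\cong\D'.
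\]
The cone of $\can_{s'}$ is generated by $\delta$, and $\D'\D_{s'}$ vanishes on the closed orbit. So the composition is an isomorphism there, and we may take it as $t_{s_a}$. By Lemma \ref{L:TJ}(2), $\theta_{s_a}$ is $1-y_a$ times a unit.

3) Suppose $ss'$ has order $3$. Then $s_a=ss's$ and $\check a=2(\check\alpha_s+\check\alpha_{s'})$. With $\xi=x^{\check\alpha_s+\check\alpha_{s'}}$ we have $y_a=\xi^2$ and $c_{s_a}=(1-\xi)^2(1-\xi^2)$. Write $\D'\D_s=\D_\nu$. Then $s'$ is a real step from $\nu$, and $x^{\check\alpha_{s'}}\in S_\nu$ acts as $\xi\star\id$. Consider the composition
\[
\D_\nu\D_{s'}\D_s\xrightarrow{t\star\id}\D_\nu\D_s=\D'\D_s\D_s\xrightarrow{\id\star\can\star\id}\D'\Na_s\D_s\cong\D'.
\]
The second map is an isomorphism on the closed orbit, as before. So is the first: its cone is a sum of shifts of objects $\D_\mu\D_s$, where $O_\mu$ is neither the closed orbit nor $O_\nu$. So we may take the composition as $t_{s_a}$. After convolution with $\cT_J$, each of the two maps is $1-\xi$ times an isomorphism of comodules, by Lemmas \ref{L:rank1}(3) and \ref{L:TJ}(2). Hence $\theta_{s_a}$ is $(1-\xi)^2$ times a unit.

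In each case $s_a$ preserves the factors up to $S^\times$, so it does not matter on which side they are written. Dividing by $c_{s_a}$ gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{T:dem}}\label{SS:pfdem}
First let $\bfk=\ZZ$, so that $S^\times=\{\pm x^v\}$. By Lemma \ref{L:filt}(1), the centralizer of $S$ in $\cA$ is $S$. Conjugation by $\tau_a$ acts on $S$ as $s_a$.

\emph{Normalization of $\tau_a$.} Apply Lemma \ref{L:filt}(2) to $Z=\{v\le s_a\}$. We find $f\in Q$ such that $(1-y_a)^{-1}(f-\tau_a)\in\cA$. Then $f\in\cA\cap Q=S$. The element $\tau_a^2$ lies in $S^\times$. Modulo $(1-y_a)\cA$ we have
\[
\tau_a^2\equiv\tau_af=s_a(f)\tau_a\equiv s_a(f)f .
\]
Since $(1-y_a)\cA\cap S=(1-y_a)S$, it follows that $f$ is a unit in $S/(1-y_a)$.

The vector $\check a$ is primitive or twice a primitive vector, because $\pair{a,\check a}=2$. So $S/(1-y_a)$ is a Laurent polynomial ring over $\ZZ$, $\ZZ[\sqrt{-1}]$ or $\ZZ[\ZZ/2]$. In each case every unit is the image of some $\pm x^v$. (In the last case a unit is a pair of signed monomials that are congruent modulo $2$.) After rescaling $\tau_a$ we may therefore assume that
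\[
\partial_a:=(1-y_a)^{-1}(1-\tau_a)\in\cA .
\]
Now $\tau_a^2$ is a signed monomial congruent to $1$ modulo $1-y_a$, so it is a power of $y_a$. It is also fixed by $s_a$. Hence $\tau_a^2=1$.

\emph{Braid relations.} Let $a\ne b$, let $m$ be the order of $s_as_b$, and put $z=(\tau_a\tau_b)^m\in S^\times$. Both $s_a$ and $s_b$ invert $z$. So the exponent of $z$ lies in $\QQ\check a\cap\QQ\check b=0$, and $z=\pm1$. Let $\tau=\tau_a\tau_b\cdots$ have $m-1$ factors, and let $c\in\{a,b\}$ be the next letter. Then $\tau\tau_c\tau^{-1}=z\tau_b$.

By \eqref{E:dem}, the group generated by $y_a$ and $y_b$ is stable under $s_a$ and $s_b$. It maps injectively to $X_*(A)$. Hence $\tau y_c\tau^{-1}=y_b$. If $z=-1$, then
\[
\tau\partial_c\tau^{-1}+\partial_b=\frac{2}{1-y_b}
\]
would lie in $\cA\cap Q=S$, which is false. So $z=1$.

\emph{Conclusion.} The $\tau_a$ define an isomorphism $Q\rtimes W_0\cong\cA_Q$ under which $\cD\subset\cA$. For each $w\in W_0$ choose a reduced word $s_{a_1}\cdots s_{a_l}$. The product $\partial_{a_l}\cdots\partial_{a_1}$ lies in $\cA_{\{v\le w\}}$. By Lemmas \ref{L:filt}(3) and \ref{L:tau}, its component in $\theta_wQ$ generates $\theta_wc_w^{-1}S$. By Lemma \ref{L:filt}(2), these products form a basis of $\cA$ as a left and as a right $S$-module. Hence $\cA=\cD$.

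Finally let $\bfk$ be a field. The filtration in Lemma \ref{L:filt} shows that $\cA$ is obtained from its integral version by extension of scalars. So the elements $\tau_a$ and $\partial_a$, their relations, and the basis above are inherited from $\ZZ$. The element $1-y_a$ remains nonzero. The theorem follows. \qed

\section{Structure theorem for general real groups}\label{S:str}

We now prove Theorem \ref{T:main}. The real form $\GR$ is arbitrary.

\subsection{The algebra $\cE$}\label{SS:E}
Put
\[
C_{\bg}=\Theta\cT_\oplus=\cT_{\underline d}\cT_J\cT_\oplus,\qquad \cT_{\bg}=\cT_0C_{\bg}=\Xi\cT_\oplus,\qquad \cE=\End_\cN(C_{\bg}).
\]
The group $W_0$ acts on $\End(\cT_J\cT_\oplus)$ through $w\mapsto d^{-1}wd\in W_J$, as in Section \ref{SS:TJ}. There is a ring homomorphism
\[
j\colon\End(\cT_J\cT_\oplus)\to\cE,\qquad \phi\mapsto\id_{\cT_{\underline d}}\star\phi .
\]

\begin{Prop}\label{P:hom}
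For $C,C'\in\SBim$, the map $\phi\ot D\mapsto\phi\circ(D\star\id_{C'})$ is an isomorphism
\[
\Hom_\cN(\Theta C',C)\ot_S\cD\isom\Hom(\Xi C',\cT_0C).
\]
\end{Prop}
\begin{proof}
By adjunction we may take $C'=\delta$. By Proposition \ref{P:N} and Lemma \ref{L:anti}(2), we have $\Hom_\cN(\Theta,C)=N^0(\D_d\cT_J,C)$. So it suffices to show that the natural map
\[
\psi_\cK\colon N^\bullet(\D_d\cT_J,\cK)\ot_S\cD\to\Hom^\bullet(\D'\cT_J,\cT_0\cK)
\]
is an isomorphism for all $\cK\in\cH$. Both sides are antispherical functors of $\cK$. So it suffices to treat $\cK=\Na_y$ with $y\in\IW$.

If $y\notin W_IdW_J$, move $\cT_J$ to the second argument by adjunction. Both sides then vanish by Lemma \ref{L:anti}(2). Otherwise $y=dv$ with $v\in W_J$, by Lemma \ref{L:d}(1). The object $\D_d\cT_J$ has a flag in which each $\D_{dv'}$, $v'\in W_J$, occurs once. By Proposition \ref{P:N}(2) and Lemma \ref{L:TJ}(3), the $S$-module $N^\bullet(\D_d\cT_J,\Na_{dv})$ is freely generated by $\can_d\star\epsilon_{\Na_v}$. Under \eqref{E:cofree}, the image of this generator corresponds to the comodule map
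\[
\id\star\can_d\star\iota_{\Na_v}\colon\cT_0\D_d\cT_J\to\cT_0\Na_d\Na_v\cT_J .
\]
This is an isomorphism by \eqref{E:Xi}. By Lemma \ref{L:filt}(1) and Theorem \ref{T:dem}, it freely generates the target of $\psi_\cK$ over $\cA=\cD$.
\end{proof}

\begin{Thm}[Endomorphismensatz]\label{T:end}
There is a unique action of $W_0$ on the ring $\cE$ for which $S\to\cE$ and $j$ are equivariant. The module $\cB=\cE\ot_S\cD$ is a subring of $(\cE\ot_SQ)\rtimes W_0$, and $\End(\cT_{\bg})\cong\cB$. For $C\in\SBim$ there is a natural isomorphism of right $\cB$-modules
\[
\Hom(\cT_{\bg},\cT_0C)\cong\Hom_\cN(C_{\bg},C)\ot_\cE\cB .
\]
\end{Thm}
\begin{proof}
By Proposition \ref{P:hom}, multiplication identifies $\cE\ot_S\cD$ with $\End(\cT_{\bg})$. The latter is projective over $S$ by Theorem \ref{T:tilt} and adjunction. Since $1$ is part of an $S$-basis of $\cD$, the ring $\cE$ is torsion-free. It is the intersection of $\End(\cT_{\bg})$ with $\cE\ot_SQ$.

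We claim that the image of $j$ spans $\cE\ot_SQ$ over $Q$. Let $u\colon\D_d\to\cT_{\underline d}$ be the canonical map. Lemma \ref{L:TJ}(3), applied to each letter of $\underline d$, gives $u'\colon\cT_{\underline d}\to\D_d$ with $u'u=c_d$. Let $g\in\End_{\cH}(C_{\bg})$. Since $\D_d$ is invertible, $(u'\star\id)\,g\,(u\star\id)=\id_{\D_d}\star\phi$ for some $\phi\in\End(\cT_J\cT_\oplus)$. After convolution with $\cT_0$, the map $u\star\id$ becomes invertible by \eqref{E:Xi}. We obtain $c_d\,g=j(\phi)$ in $\cE$. The element $c_d$ is nonzero in $S$ because $d\in\IW$. This proves the claim, and with it the uniqueness of the action.

By Lemma \ref{L:TJ}(1) and the definition of $\theta_w$, we have $j(\phi)\,\theta_w=\theta_w\,j(w(\phi))$. Since $j(\phi)$ commutes with $S$, conjugation by the unit $s_a\in\cD$ sends $j(\phi)$ to $j(s_a(\phi))$. It acts on $S$ by $s_a$. So conjugation by $W_0\subset\cD^\times$ preserves $\cE\ot_SQ$, and hence $\cE$. This is the required action. It follows that $\End(\cT_{\bg})\ot_SQ$ is the crossed product $(\cE\ot_SQ)\rtimes W_0$. The last statement is Proposition \ref{P:hom}.
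\end{proof}

\subsection{The real Soergel functor}
Let $\BigT=\add\cT_{\bg}$. It is stable under $\SBim$, since $\SBim=\add\cT_\oplus$. It also contains $\cT\cT_J$ for every tilting sheaf $\cT$. Indeed, each $\cT_0\Na_y\cT_J$ is zero or a shift of $\Xi$, by Lemma \ref{L:anti}(2) and \eqref{E:Xi}. So $\cT\cT_J$ lies in the thick subcategory generated by $\Xi$. By Lemma \ref{L:heart} it lies in $\add\Xi$.

We identify right $\cB$-modules with contravariant additive functors $V$ on $\BigT$. Soergel bimodules act on them by $(V\star C)(\cP)=V(\cP C')$, where $C'$ is determined by $(C')^\vee=C$. The \emph{real Soergel functor} is
\[
\VV_\RR\colon\TGR\to\rmod\cB,\qquad \VV_\RR(\cT)=\Hom(\cT_{\bg},\cT).
\]
By adjunction it commutes with the actions of $\SBim$.

\begin{Lem}\label{L:tobig}
The functor $\VV_\RR$ is bijective on $\Hom(\cT,\cG)$ if $\cT$ is tilting and $\cG\in\BigT$.
\end{Lem}
\begin{proof}
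The functor commutes with the action of the rigid category $\SBim$. So we may take $\cG=\Xi=\cF\cT_J$, with $\cF=\cT_0\cT_{\underline d}$. Write $\epsilon_\cT=\id_\cT\star\epsilon$, and consider the beginning of the bar complex
\[
\cT\cT_J\cT_J\xrightarrow{\ \epsilon_{\cT\cT_J}-\epsilon_\cT\star\id\ }\cT\cT_J\xrightarrow{\ \epsilon_\cT\ }\cT\to0 .
\]
It becomes split exact after convolution with $\cT_J$. Since $\cT_J$ is self-dual, $\Hom(-,\cF\cT_J)$ turns it into a left exact sequence. Its first two terms lie in $\BigT$.

Let $g\colon\VV_\RR(\cT)\to\VV_\RR(\cG)$ be a morphism. By left exactness there is a unique $f\colon\cT\to\cG$ with $g(\epsilon_\cT)=f\epsilon_\cT$. For $\cP\in\BigT$ and $\phi\colon\cP\to\cT$ we get
\[
g(\phi)\,\epsilon_\cP=g\bigl(\epsilon_\cT\circ(\phi\star\id)\bigr)=f\epsilon_\cT\circ(\phi\star\id)=f\phi\,\epsilon_\cP .
\]
Left exactness for $\cP$ gives $g(\phi)=f\phi$. So $g=\VV_\RR(f)$.
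\end{proof}

\begin{Lem}\label{L:embed}
There is $r\in R^W$, with nonzero image in $S$, which has the following property. For every $C\in\SBim$ there is a triangle $\cT_0C\xrightarrow{u}\cG\to\cQ\to$ with $\cG\in\BigT$, such that
\begin{enumerate}
\item $r\cdot\id_{\cT_0C}$ factors through $u$;
\item $r$ acts injectively on $\Hom(\cT,\cT_0C)$ and on $\Hom(\cT,\cQ)$ for every tilting sheaf $\cT$.
\end{enumerate}
\end{Lem}
\begin{proof}
By convolution and adjunction we may take $C=\delta$. Let $u$ be the composition
\[
\cT_0\cong\cT_0\Na_d\D_{d^{-1}}\xrightarrow{u_1}\cT_0\Na_d\cT_J\D_{d^{-1}}\cong\Xi\D_{d^{-1}}\xrightarrow{u_2}\Xi\cT_{\underline{d^{-1}}},
\]
where $u_1$ comes from Lemma \ref{L:TJ}(4). The same lemma gives a map $\Xi\D_{d^{-1}}\to\cT_0$ whose composition with $u_1$ is $d(c_{w_J})$. This map extends along $u_2$, because the cone of $u_2$ is a complex of tilting sheaves in degrees $\ge0$. The element $d(c_{w_J})$ is nonzero in $S$, because $\Phi'\cap\Phi_I=\varnothing$. Since $S$ is finite over $R^W$, it divides the nonzero image of some $r\in R^W$. This gives (1).

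Consider the objects $\cF$ such that, for all tilting $\cT$, we have $\Hom^{<0}(\cT,\cF)=0$ and $r$ is injective on $\Hom(\cT,\cF)$. This class is closed under extensions. By Theorem \ref{T:tilt} and adjunction, it contains $\cT_0\Na_yC'[-i]$ for $y\in\IW$, $C'\in\SBim$ and $i\ge0$. So it contains $\cT_0$ and the cone of $u_2$. The cone of $u_1$ is a successive extension of objects $\cT_0\Na_{dv}\D_{d^{-1}}$ with $v\in W_J$. These lie in the class, since $dv\in\IW$ and $\D_{d^{-1}}$ is a complex of Soergel bimodules in degrees $\ge0$. Hence $\cQ$ lies in the class, and (2) follows.
\end{proof}

\begin{Thm}[Struktursatz]\label{T:str}
The functor $\VV_\RR$ is fully faithful.
\end{Thm}
\begin{proof}
It suffices to consider morphisms from $\cT=\cT_0C'$ to $\cT_0C$. By Lemma \ref{L:embed}(1), $r\cdot\id_\cT$ factors through an object of $\BigT$. So a morphism out of $\cT$ is killed by $r$ if its composition with every map from $\BigT$ to $\cT$ vanishes. By Lemma \ref{L:embed}(2), such a morphism is zero if its target is $\cT_0C$ or $\cQ$. In particular $\VV_\RR$ is faithful.

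Let $g\colon\VV_\RR(\cT)\to\VV_\RR(\cT_0C)$. By Lemma \ref{L:tobig}, $\VV_\RR(u)\,g=\VV_\RR(f)$ for some $f\colon\cT\to\cG$. The composition $\cT\to\cG\to\cQ$ is zero by the previous paragraph. So $f=uf'$ for some $f'\colon\cT\to\cT_0C$. The map $\VV_\RR(u)$ is injective by Lemma \ref{L:embed}. Hence $g=\VV_\RR(f')$.
\end{proof}

\begin{Cor}\label{C:model}
The category $\TGR$ is equivalent to the full subcategory
\[
\add\bigl(\Hom_\cN(C_{\bg},\cT_\oplus)\ot_\cE\cB\bigr)\subset\rmod\cB,
\]
and $\cM_{\GR}$ is its bounded homotopy category. If $\bfk$ is a field, then $\VV_\RR$ induces a fully faithful functor $\hTGR\to\rmod(\cB\ot_R\widehat R)$.
\end{Cor}
\begin{proof}
Combine Theorems \ref{T:tilt}, \ref{T:end} and \ref{T:str}. The last statement follows by flat base change, since $\cB$ and the modules $\VV_\RR(\cT)$ are finite over $R$.
\end{proof}

\begin{Cor}\label{C:qs}
Let $\GR$ be quasi-split, and assume that $G$ has connected center.
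\begin{enumerate}
\item We have $\End(\Xi)\cong\cD\ot_{R^W}R$. The functor $\Hom(\Xi,-)$ from tilting sheaves to modules over this ring is fully faithful, and it takes convolution with $C\in\SBim$ to $-\ot_RC$.
\item Assume also that $\Pi$ is part of a basis of $X^*(A)$, as is the case if $G$ is adjoint or $\GR=\GL_n(\RR)$. Then $\Xi$ has a direct summand with endomorphism ring $S^{W_0}\ot_{R^W}R$. This summand corepresents a fully faithful functor
\[
\TGR\to\rmod(S^{W_0}\ot_{R^W}R),
\]
which sends $\cT_0$ to $S$ and takes convolution with $C$ to $-\ot_RC$.
\end{enumerate}
\end{Cor}
\begin{proof}
(1) Here $I=\varnothing$, $d=e$ and $W_J=W$. We have $\cT_JC\in\add\cT_J$, so $\BigT=\add\Xi$. Also $\Hom(\cT_J,C)=C$, so $\Hom_\cN(\Theta,C)=S\ot_RC$. Proposition \ref{P:hom} now gives $\End(\Xi)$, and Theorem \ref{T:str} gives full faithfulness. Comultiplication defines a natural $\cD$-linear map $\Hom(\Xi,\cT)\ot_R\Hom(\cT_J,C)\to\Hom(\Xi,\cT C)$. It is bijective for $\cT=\cT_0C'$, by Proposition \ref{P:hom}.

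(2) We claim that $S$ is finite projective over $S^{W_0}$ and that $\cD=\End_{S^{W_0}}(S)$. This may be checked after adjoining roots of unity to $\bfk$. Then there is a character $\chi$ of $X_*(A)$ with $\chi(\check a)=(-1)^{m_a}$ for $a\in\Pi$. In the basis $\chi(v)x^v$ the signs in \eqref{E:dem} disappear. By our hypothesis, the Pittie--Steinberg theorem applies as in Section \ref{SS:TJ}. So $S$ is a free Frobenius extension of $S^{W_0}$, whose trace lies in $\cD$. The trace generates $\End_{S^{W_0}}(S)$ as an $S$-bimodule, which proves the claim. A projection of $S$ onto $S^{W_0}$ is then a full idempotent of $\cD$. It cuts out the required summand of $\Xi$.
\end{proof}

\begin{Ex}
For $\GR=\SL_2(\RR)$ we have $S=\bfk[x^{\pm1}]$, $s(x)=x^{-1}$ and $\partial=(1+x)^{-1}(1-s)$. Suppose that $2$ is invertible. Near $x=-1$ the ring $\cD$ is a matrix algebra over $S^{W_0}$. Near $x=1$ it is the crossed product $S\rtimes W_0$, which has two simple modules at that point. This accounts for the separate treatment of $\SL_2(\RR)$, a group which is not nice, in \cite{IY}.
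\end{Ex}

\section{Koszul duality in characteristic two}\label{S:KD}

In this section $\bfk$ is a field of characteristic $2$ and $\GR=\GL_n(\RR)$. Thus $W_0=W$ is the symmetric group.

\begin{Ex}\label{Ex:gl1}
Let $n=1$. The only indecomposable object of $\hTGR$ has endomorphism ring $\bfk[[u]]$, which is of rank two over $\widehat R=\bfk[[u^2]]$. The Vogan dual category is $D^b_{\GL_1}(\mathrm{pt})$. The Ext algebra of its simple object has rank one over $H^*_{\GL_1}(\mathrm{pt})$. So there is no $\widehat R$-linear duality between the two of the kind given in \cite[Theorem 1.9]{IY}.
\end{Ex}

\subsection{The dual category}
The category $D^b_{\GL_n}(\check X\times\check X)$ acts on $D^b_{\GL_n(\RR)}(\check X)$ by convolution. Let $E_s$ be the constant sheaf on the closure of the orbit indexed by $s$, so that $\cF E_s=\pi_s^*\pi_{s*}\cF$. It is self-dual up to shift. Let $E_0$ be the constant sheaf on $\check X(\RR)$. The category $\cC$ consists of the direct summands of sums of shifts of the objects $E_0E_{s_1}\cdots E_{s_l}$. Put
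\[
R^\bullet=H^*_{\GL_n}(\check X)=\bfk[z_1,\dots,z_n],\qquad S^\bullet=H^*_{\GL_n(\RR)}(\check X(\RR))=\bfk[u_1,\dots,u_n].
\]
Here the $z_i$ are Chern classes and the $u_i$ are Stiefel--Whitney classes. Restriction sends $z_i$ to $u_i^2$. We have $H^*_{\GL_n(\RR)}(\mathrm{pt})=(S^\bullet)^W$ and
\[
\cB^\bullet:=H^*_{\GL_n(\RR)}(\check X)=(S^\bullet)^W\ot_{(R^\bullet)^W}R^\bullet .
\]
Let $\HH=H^*_{\GL_n(\RR)}(\check X,-)$, a functor to graded $\cB^\bullet$-modules. Then $\HH(E_0)=S^\bullet$. The projective bundle formula gives $\HH(\cF E_s)=\HH(\cF)\ot_{(R^\bullet)^s}R^\bullet$.

\begin{Prop}\label{P:H}
The functor $\HH$ is fully faithful on $\cC$.
\end{Prop}
\begin{proof}
We prove the analogs of Lemmas \ref{L:tobig} and \ref{L:embed}, with the sums of shifted constant sheaves on $\check X$ in place of $\BigT$. The proof of Theorem \ref{T:str} then applies without change.

Let $\pi\colon\check X\to\mathrm{pt}$ and $\cF\in\cC$. By the real and complex projective bundle formulas, $\pi_*\cF$ is a sum of shifted constant sheaves. Hence
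\[
\Hom^\bullet(\cF,\pi^!\bfk)=\Hom_{(S^\bullet)^W}(\HH\cF,(S^\bullet)^W)=\Hom_{\cB^\bullet}(\HH\cF,\HH\pi^!\bfk).
\]
This is the analog of Lemma \ref{L:tobig}.

Call $\cK\in D^b_{\GL_n}(\check X\times\check X)$ \emph{even} if its $!$-restriction to each orbit is a sum of even shifts of the constant sheaf. This property is preserved by convolution with $E_s$; see \cite[Section 4.1]{JMW}. Consider the $S^\bullet$-bimodule $F(\cK)=\Hom^\bullet(E_0,E_0\cK)$. Up to shift, it is the equivariant cohomology of the $!$-restriction of $\cK$ to $\check X(\RR)\times\check X(\RR)$. Suppose $\cK$ is the $*$-extension of the constant sheaf on the orbit indexed by $w$. The real points of this orbit form one $\GL_n(\RR)$-orbit. So $F(\cK)$ is a shift of the bimodule $S^\bullet_w$, in which the two actions differ by $w$. There are no nonzero bimodule maps $S^\bullet_w\to S^\bullet_v$ for $v\ne w$. Hence, for even $\cK$, all connecting maps in the filtration by orbits vanish, and $F(\cK)$ is free over $S^\bullet$.

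Let $E$ be the constant sheaf on $\check X\times\check X$, shifted by $2\dim_\CC\check X$. The Gysin map from the unit object to $E$ has even cone. Its composition with restriction to the diagonal is the Euler class of $\check X$. This class divides $r=\prod_{i\ne j}(z_i-z_j)\in(R^\bullet)^W$, which is nonzero in $S^\bullet$. Let $C$ be a product of objects $E_s$. We obtain a triangle $E_0C\xrightarrow{u}E_0EC\to\cQ\to$ such that $r\cdot\id$ factors through $u$. The middle term is a sum of shifted constant sheaves, since $E_0E$ is a shift of $\pi^*\pi_*E_0$. By adjunction and the previous paragraph, $r$ acts injectively on $\Hom^\bullet(\cF,E_0C)$ and on $\Hom^\bullet(\cF,\cQ)$ for $\cF\in\cC$. The constant sheaf lies in $\cC$, as a summand of $E_0E$. This is the analog of Lemma \ref{L:embed}.
\end{proof}

We make $R$ an $R^\bullet$-algebra by $z_i\mapsto e^{v_i}-1$, where $v_1,\dots,v_n$ is the standard basis of $X_*(T)$.

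\begin{Thm}\label{T:KD}
There is an additive functor $\kappa\colon\cC\to\TGR$ with the following properties.
\begin{enumerate}
\item There are natural isomorphisms $\kappa(\cF[1])\cong\kappa(\cF)$ and $\kappa(\cF E_s)\cong\kappa(\cF)\cT_s$, and $\kappa(E_0)\cong\cT_0$.
\item It induces isomorphisms $\Hom^\bullet(\cF,\cF')\ot_{R^\bullet}R\isom\Hom(\kappa\cF,\kappa\cF')$.
\item It induces a bijection between the indecomposable objects of $\cC$, up to isomorphism and shift, and the indecomposable objects of $\hTGR$, up to isomorphism.
\item It extends to a triangulated functor $K^b(\cC)\to\cM_{\GR}$ whose image generates $\cM_{\GR}$ as a thick subcategory.
\end{enumerate}
\end{Thm}
\begin{proof}
Map $S^\bullet$ to $S$ by $u_i\mapsto x^{v_i}-1$. In characteristic $2$ the signs in \eqref{E:action} disappear, so this map is $W$-equivariant. It is compatible with $R^\bullet\to R$, because $e^{v_i}-1$ maps to $x^{2v_i}-1=(x^{v_i}-1)^2$. The rings $R$ and $S$ are obtained from $R^\bullet$ and $S^\bullet$ by inverting the invariant element $\prod_i(1+z_i)$. Hence
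\[
\cB^\bullet\ot_{R^\bullet}R\cong S^W\ot_{R^W}R .
\]
The module $\HH(E_0E_{s_1}\cdots E_{s_l})\ot_{R^\bullet}R$ is the one attached to $\cT_0\cT_{s_1}\cdots\cT_{s_l}$ by Corollary \ref{C:qs}(2). So we can define $\kappa(\cF)$ as the tilting sheaf corresponding to $\HH(\cF)\ot_{R^\bullet}R$. Properties (1) and (2) follow from Proposition \ref{P:H} and Corollary \ref{C:qs}. Property (4) follows from Theorem \ref{T:tilt}.

For (3), note that both categories are Krull--Schmidt. Let $\cF$ be indecomposable. Then $\End^\bullet(\cF)\ot_{R^\bullet}\bfk$ is a finite-dimensional graded algebra whose degree zero part is local. Such an algebra is local \cite{GG}. So $\End^\bullet(\cF)\ot_{R^\bullet}\widehat R$ is local, and the image of $\cF$ in $\hTGR$ is indecomposable. Suppose two indecomposable objects $\cF,\cF'$ have isomorphic images. By locality, some composition of homogeneous maps $\cF\to\cF'[i]\to\cF[j]$ becomes invertible. It is not nilpotent in the finite-dimensional algebra above, so $j=0$ and it is an automorphism. Hence $\cF\cong\cF'[i]$. Finally, every indecomposable object of $\hTGR$ is a summand of an object in the image of $\kappa$, by Theorem \ref{T:tilt}. So it is the image of an indecomposable object.
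\end{proof}

\end{document}
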